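\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\On}{\mathrm{On}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The Chang model under Woodin cardinals.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Chang model, the least inner model closed under countable sequences. We show that a proper class of Woodin cardinals makes its theory absolute under set forcing, and makes all its sets of reals universally Baire, hence determined. Forcing absoluteness and determinacy were known from a proper class of Woodin limits of Woodin cardinals. For determinacy we need only $\omega+1$ Woodin cardinals, while in consistency strength $\omega$ are necessary. The main step is a theorem of ZFC: a transitive model of ZFC which contains all the reals and has a strong cardinal is correct about the theory of the Chang model and about its sets of reals.
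\end{abstract}

\section{Introduction}

Suppose we repeat G\"odel's construction of $L$ with formulas of $\mathcal{L}_{\omega_1\omega}$, allowing countably many parameters. The result is the \emph{Chang model} $C_{\omega_1\omega}$ of \cite{chang}, which we denote simply by $C$. It contains $L(\R)$. The inner models $C^*$ of \cite{kmv} and $C^2(\omega)$ of \cite{mv} can be constructed inside it.

For $L(\R)$, a proper class of Woodin cardinals gives both determinacy and a forcing absolute theory. For $C$, Woodin obtained these conclusions from a much stronger hypothesis, a proper class of Woodin limits of Woodin cardinals (\cite[Corollary 3.1.7]{larson}, \cite{woodin}). Gappo and Sargsyan \cite{gs} derived determinacy in $C$ from a hod pair, which again has a Woodin limit of Woodin cardinals. On the other hand, Mitchell \cite{mitchell} obtained a weak form of a sharp for $C$ from an extender of length about $\kappa^{+\omega_1}$, which suggests that $C$ is not far from $L(\R)$. To our knowledge it has remained open whether Woodin cardinals alone do for $C$ what they do for $L(\R)$.

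In this paper we show that they do. If there is a proper class of Woodin cardinals, then the theory of $C$ with real parameters is the same in all set forcing extensions, and every set of reals in $C$ is universally Baire (Corollary~\ref{class}). Already $\omega+1$ Woodin cardinals imply $C\models\mathrm{AD}$ (Theorem~\ref{main}).

We rely on a fact also used by Magidor and V\"a\"an\"anen \cite{mv}: a model built by quantifying over countable sets is unchanged when we pass to a universe with the same countable sequences. They apply this to the ultrapower of $L^\mu$, where $C$ can be read off from an iterate (\cite{dehornoy}). Following Woodin, they apply it also to the stationary tower, which they match with a Levy collapse. It is this matching of countable sequences that calls for a Woodin limit of Woodin cardinals. Matching only the \emph{reals} is much cheaper. We show that the reals are all that matters (Theorem~\ref{inner}). To do so we change an infinite iteration one step at a time, each change being made by embeddings between countably closed models.

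Theorem~\ref{inner} is close to the work of Mitchell, although we use neither his theorem nor his forcing. The plan of iterating a countably closed model with a long extender, and of studying the gaps in a countable set of stages, is from \cite{mitchell}. The use of types of finite depth, with the depth tending to infinity, is due to Gitik \cite{gitik} and is essential also in \cite{mitchell}. Lemma~\ref{kunen} is a form of a lemma of Kunen \cite{kunen}, who first used countably closed ultrapowers to study $C$. Sections~\ref{terms}--\ref{innersec} are self-contained. In Section~\ref{forcing} we quote standard facts about small mice and the stationary tower.

\section{The inner model $C$.\label{terms}}

We shall answer the following questions:
\begin{enumerate}
\item[Q1:] Do the reals determine the theory of $C$?
\item[Q2:] Do Woodin cardinals make the theory of $C$ forcing absolute?
\item[Q3:] Do Woodin cardinals imply that $C$ satisfies AD?
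\end{enumerate}

We first present $C$ by means of terms, by recursion on $\alpha$. A formula of \emph{level} $\alpha$ is built from atomic formulas $x\in y$ and $x=y$, where $x$ and $y$ are variables or terms of rank $<\alpha$, by negation, countable conjunction, and quantifiers $\exists x\in C_\beta$ with $\beta\le\alpha$. A \emph{term of rank} $\alpha$ is an expression
$$\tau=\{x\in C_\alpha:\psi(x)\},$$
where $\psi$ has level $\alpha$. Its value is denoted $|\tau|$, and $C_\alpha$ is the set of values of the terms of rank $<\alpha$. The sets $C_\alpha$ are transitive, and their union is $C$.

A term or a sentence $\sigma$ is given by an $\omega$-sequence of ordinals together with a real, its \emph{pattern}. If $p$ is an increasing map defined on the ordinals of $\sigma$, then substitution gives a term or a sentence $p(\sigma)$.

\begin{definition}
An increasing map $p$ from a countable set of ordinals into $\On$ is \emph{faithful} if $\sigma$ and $p(\sigma)$ have the same truth value for every sentence $\sigma$ whose ordinals are in $\dom(p)$.
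\end{definition}

Inverses and compositions of faithful maps are faithful. Every real is definable by a formula of $\mathcal{L}_{\omega_1\omega}$ without parameters, so faithful maps preserve statements with real parameters. A transitive model of enough set theory which is closed under $\omega$-sequences contains all the sentences formed from its ordinals and evaluates them correctly. It is therefore correct about faithfulness.

We use the following test twice. A countable set of ordinals is \emph{below} a set $Z$ if it is a subset of some ordinal in $Z$.

\begin{lemma}\label{test}
Let $\F$ be a class of countable increasing partial maps on $\On$. Suppose that every $p\in\F$ satisfies:
\begin{enumerate}
\item[(a)] For every countable $Y$ below $\dom(p)$ there is $q\in\F$ such that $\dom(p)\cup Y\subseteq\dom(q)$ and $q\circ p^{-1}$ is faithful.
\item[(b)] There is $p'$ with the same domain as $p$ such that $p'\circ p^{-1}$ is faithful, and for every countable $Y$ below $\ran(p')$ there is $q\in\F$ with $p'\subseteq q$ and $Y\subseteq\ran(q)$.
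\end{enumerate}
Then every $p\in\F$ is faithful.
\end{lemma}

\begin{proof}
We show, for all $p\in\F$ simultaneously, that $\sigma$ is equivalent to $p(\sigma)$. We use induction on the level $\alpha$ of $\sigma$, and for fixed $\alpha$ on the depth of $\sigma$, counting terms as single symbols.

Suppose $\sigma$ is $\tau=\tau'$ or $\tau\in\tau'$. Let $\gamma<\alpha$ be the larger of the two ranks. Let $\epsilon_\tau(x)$ be $\psi(x)$ if $\tau=\{x\in C_\gamma:\psi(x)\}$, and let it be $x\in\tau$ if $\tau$ has rank $<\gamma$. Then $\sigma$ is equivalent, respectively, to
$$\forall x\in C_\gamma(\epsilon_\tau(x)\leftrightarrow\epsilon_{\tau'}(x))$$
or to
$$\exists y\in C_\gamma(\epsilon_{\tau'}(y)\wedge\forall x\in C_\gamma(x\in y\leftrightarrow\epsilon_\tau(x))).$$
These sentences have level $\gamma$, and the translation commutes with $p$.

Negation and conjunction are immediate. Suppose $\sigma$ is $\exists x\in C_\beta\,\psi(x)$. If $\psi(\tau)$ holds for a term $\tau$ of rank $<\beta$, apply (a) to the ordinals of $\tau$. By the induction hypothesis $q(\psi(\tau))$ holds. Hence so does $q(\sigma)$, and therefore $p(\sigma)$. Conversely, if $p(\sigma)$ holds, then so does $p'(\sigma)$. Apply (b) to the ordinals of a term $\tau'$ which witnesses this. By the induction hypothesis $\psi(q^{-1}(\tau'))$ holds, whence so does $\sigma$.
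\end{proof}

\section{Products of extenders.\label{products}}

In this paper an \emph{extender on} $\kappa$ is the restriction $F=j\rest V_{\kappa+1}$ of an elementary embedding $j:V\to M$ with critical point $\kappa$ and $M^\kappa\subseteq M$. Equivalently, $F$ gives an elementary extension $(B,\in,F(Z))_{Z\subseteq V_\kappa}$ of $(V_\kappa,\in,Z)_{Z\subseteq V_\kappa}$, where $B$ is transitive and contains $\kappa$ and all its own subsets of size $\le\kappa$. This is absolute for inner models closed under $\kappa$-sequences.

The elements of $B=F(V_\kappa)$ are the \emph{seeds} of $F$. A seed $a$ determines the ultrafilter $F_a=\{Z\subseteq V_\kappa:a\in F(Z)\}$. We write $j_F:V\to M_F$ for the ultrapower. Thus $M_F^\kappa\subseteq M_F$, and every element of $M_F$ is $j_F(f)(a)$ for some function $f$ on $V_\kappa$ and some seed $a$.

We recall the finite support presentation of iterated ultrapowers. Let $\vec F=\la F^\nu:\nu\in I\ra$, where $I$ is well-ordered and $F^\nu$ is an extender on $\kappa_\nu$. A \emph{code} is a pair $(a,f)$. Here $a=\la a_\nu:\nu\in u\ra$ for a finite \emph{support} $u\subseteq I$, each $a_\nu$ is a seed of $F^\nu$, and $f:\prod_{\nu\in u}V_{\kappa_\nu}\to\On$. ``Almost all'' refers to the Fubini product of the ultrafilters $F^\nu_{a_\nu}$, with the least index outermost. If $b$ has support containing $u$ and $a_\nu=j_{F^\nu}(h_\nu)(b_\nu)$ for $\nu\in u$, we \emph{lift} the code to $b$ by composing $f$ with the maps $h_\nu$. Two codes are compared by lifting them to a common $b$ and comparing the functions almost everywhere. This is a set-like linear preorder.

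A countable sequence of seeds is a seed. So countably many codes can be lifted to finite parts of one countable sequence $a=\la a_\nu:\nu\in S\ra$, and we then write them as $(a,f_n)$. Given countably many statements true almost everywhere, we can choose points $x_\nu$ by recursion on $\nu\in S$ so as to satisfy them all. Hence the preorder is well-founded. The rank of a code is its \emph{value} $[a,f]_{\vec F}$. Every ordinal is a value. We write $i_{\vec F}(\alpha)$ for the value of the constant $\alpha$. For a single extender $[a,f]_F=j_F(f)(a)$. If all the extenders are on $\kappa$, then values are computed correctly in any inner model which contains $\vec F$ and is closed under $\kappa$-sequences.

\begin{lemma}\label{split}
Suppose $\vec F=\vec G^\frown\vec H$, and either
\begin{enumerate}
\item[(1)] all the extenders are on $\kappa$, and $I$ is a bounded subset of $\kappa$, or
\item[(2)] the rank of $\vec H$ is below all the critical points of $\vec G$.
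\end{enumerate}
Then $[a^\frown b,f]_{\vec F}=[a,\;x\mapsto[b,f(x,\cdot)]_{\vec H}]_{\vec G}$.
\end{lemma}

\begin{proof}
By the definition of the Fubini product, the two sides order the codes in the same way. It remains to see that every ordinal $[a,g]_{\vec G}$ occurs on the right. For each $x$ choose a code $(b^x,f^x)$ with value $g(x)$ in $\vec H$. In case (2), $b^x$ is almost everywhere constant, and we let $f(x,\cdot)=f^x$. In case (1), the support of $b^x$ is almost everywhere a constant $v$. For $\nu\in v$ the function $b_\nu:x\mapsto b^x_\nu$ is a seed, and we let $f(x,y)=f^x(\la y_\nu(x):\nu\in v\ra)$. In both cases $[b,f(x,\cdot)]_{\vec H}=g(x)$ for almost all $x$.
\end{proof}

\begin{lemma}\label{kunen}
Suppose $G$ is an extender on $\kappa$ and $\vec F\in j_G(V_\kappa)$ is a sequence of extenders on $\kappa$. Then $i_{\vec F}(j_G(\alpha))=j_G(\alpha)$ for all $\alpha$.
\end{lemma}

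\begin{proof}
Suppose not. For every $\gamma<\kappa$, the model $M_G$ then sees a sequence of extenders in $j_G(V_\kappa)$, with critical points above $\gamma$, which moves $j_G(\alpha)$. By elementarity we can choose sequences $W_n\in V_\kappa$, $n<\omega$, such that $i_{W_n}(\alpha)>\alpha$ and the critical points of $W_n$ are above the rank of $P_n=W_0{}^\frown\cdots{}^\frown W_{n-1}$.

In a Fubini product, an ultrafilter on a set $D$ commutes with any $|D|^+$-complete ultrafilter. So the codes are ordered in the same way in $P_n{}^\frown W_n$ as in $W_n{}^\frown P_n$. By Lemma~\ref{split}(2), a code with value $\beta$ in $P_n$ has value $i_{W_n}(\beta)$ in $P_{n+1}$. Let $c_n$ be a code with value $\alpha$ in $P_n$. Then $c_0>c_1>\cdots$ in the concatenation of all the $W_n$, a contradiction.
\end{proof}

From now on $I$ is a bounded subset of $\kappa$ and all extenders are on $\kappa$. We call $\vec F$ \emph{increasing} if $\vec F\rest\nu$ is a seed of $F^\nu$ for every $\nu\in I$. Subsequences of increasing sequences are increasing.

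\begin{lemma}\label{cofinal}
Suppose $\vec F$ is increasing, $J\subseteq I$, and $J'$ is a cofinal subset of $J$. Then $i_{\vec F\rest J}=i_{\vec F\rest J'}$.
\end{lemma}

\begin{proof}
We write $j_\mu$ for $j_{F^\m u}$, and we use index sets as subscripts. By Lemmas~\ref{split} and~\ref{kunen}, if $K\subseteq I$ has largest element $\mu$, then on the ordinals
\begin{equation}\label{last}
i_K=i_{K\cap\mu}\circ j_\mu=j_\mu.
\end{equation}
Let $J_\mu=J\cap(\mu+1)$. The ordinal $i_J(\alpha)$ is the direct limit of the ordinals $i_{J_\mu}(\alpha)=j_\mu(\alpha)$, $\mu\in J$, under the maps which send the value of a code in $J_\mu$ to its value in $J_{\mu'}$, $\mu<\mu'$. We show that this map is $h=j_\mu(j_{\mu'})$, the ultrapower embedding of $M_{F^\mu}$ by $j_\mu(F^{\mu'})$. Since $h$ does not depend on $J$, it follows that $i_{J'}(\alpha)$ is the limit of a cofinal subsystem of the same system.

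Consider a code $(a^\frown b,f)$ for $J_\mu$, where $b$ is its seed at $\mu$. Let $g(x)=j_\mu(f(x,\cdot))(b)$. By Lemma~\ref{split} the value of the code in $J_\mu$ is $\gamma=[a,g]_{J\cap\mu}$. By Lemma~\ref{split} and (\ref{last}), its value in $J_{\mu'}$ is
$$[a^\frown b,\;j_{\mu'}\circ f]_{J_\mu}=[a,\;h\circ g]_{J\cap\mu}.$$
The embedding $h$ has critical point $j_\mu(\kappa)$. So it fixes $a$ and $\vec F\rest(J\cap\mu)$, and $h(g)=h\circ g$. Both its domain and its target are closed under $\kappa$-sequences. Hence $[a,h\circ g]_{J\cap\mu}=h(\gamma)$.
\end{proof}

\begin{definition}
A triple $S\subseteq D\subseteq I$ is \emph{padded} if $S$ is countable and, for every $\mu\in I\setminus D$, the least element of $D$ above $\mu$ exists and is not in $S$.
\end{definition}

\begin{corollary}\label{same}
If $\vec F$ is increasing and $S\subseteq D\subseteq I$ is padded, then every code with support in $S$ has the same value in $\vec F$ as in $\vec F\rest D$.
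\end{corollary}

\begin{proof}
The support $\{\nu_1<\dots<\nu_m\}$ cuts the rest of $I$ into intervals $J_0,\dots,J_m$, possibly empty. By Lemma~\ref{split} the value of $(a,f)$ is obtained from $f$ by applying $i_{J_m}$ to its values, then evaluating the last variable in $F^{\nu_m}$, then applying $i_{J_{m-1}}$, and so on. In $\vec F\rest D$ the same holds with $J_k\cap D$ in place of $J_k$. As the triple is padded, $J_k\cap D$ is cofinal in $J_k$, so Lemma~\ref{cofinal} applies.
\end{proof}

We want a version of this for a constant sequence of extenders, which is not increasing. Assume that $\kappa$ is a strong cardinal. Choose fixed points $\xi_\nu>\kappa$, $\nu<\kappa$, of the $\beth$-function with $\xi_\nu>\sup_{\mu<\nu}\xi_\mu$. Choose an extender $E$ on $\kappa$ whose set of seeds $B$ includes every $V_{\xi_\nu}$, and let $j=j_E$. We write $[c]_I$ for the value of a code $c$ in the constant sequence $\la E:\nu\in I\ra$.

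For $a\in B$ and $\nu<\kappa$ define \emph{types} by
$$\left\{\begin{array}{lcl}
\tp^\nu_0(a)&=&\la E_{\la w,a\ra}:w\in V_{\xi_\nu}\ra\\[2pt]
\tp^\nu_{n+1}(a)&=&\big(\tp^\nu_n(a),\;\{\tp^\nu_n(\la a,d\ra):d\in B\}\big).
\end{array}\right.$$
All these types are elements of $V_{\xi_\nu+\omega}$.

\begin{definition}
A set $X\subseteq B$ is \emph{$\nu$-rich} if
\begin{enumerate}
\item $V_{\xi_\nu}\subseteq X$ and $|X|\le\beth_{\xi_\nu+\omega+1}$,
\item $X$ contains its subsets of size $\le\kappa$, and is closed under $j(h)$ for every $h:V_\kappa\to V_\kappa$,
\item for all $a\in X$, $d\in B$ and $n<\omega$ there is $d'\in X$ such that $\tp^\nu_n(\la a,d'\ra)=\tp^\nu_n(\la a,d\ra)$.
\end{enumerate}
A sequence $\vec X=\la X_\nu:\nu\in I\ra$ is \emph{rich} if each $X_\nu$ is $\nu$-rich.
\end{definition}

Closing off in $\kappa^+$ steps shows that every seed belongs to a $\nu$-rich set $X$. By 2, $X$ is an elementary substructure of $(B,\in,E(Z))_Z$, and its transitive collapse is an extender $E^X$. We identify the seeds of $E^X$ with the elements of $X$. This preserves the ultrafilters $E_a$. The factor embedding $M_{E^X}\to M_E$ is the identity on $V_{\xi_\nu}$.

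We write $[a,f]_{\vec X}$ for values in $\la E^{X_\nu}:\nu\in I\ra$. If $\vec X$ is rich, then by the bound in 1 the part of this sequence below $\nu$ has rank less than $\xi_\nu$. In particular, the sequence is increasing.

\begin{lemma}\label{one}
Suppose $\vec X$ and $\vec X'$ are rich, $S\subseteq I$ is countable, $b\in\prod_{\mu\in S}X_\mu$ and $b'\in\prod_{\mu\in S}X'_\mu$. Suppose $(\vec X,b)$ and $(\vec X',b')$ differ only at one index $\nu\in S$, and $\tp^\nu_0(b_\nu)=\tp^\nu_0(b'_\nu)$. Then for any functions $f_n$, $n<\omega$, with supports in $S$, the map $[b,f_n]_{\vec X}\mapsto[b',f_n]_{\vec X'}$ is faithful.
\end{lemma}

\begin{proof}
The map is well defined and increasing because the ultrafilters on the two sides are the same. We may assume that $\nu$ is in every support. Let $\vec F$ and $\vec H$ be the parts of the sequence of extenders below and above $\nu$. Put
$$g_n(x,y)=[b\rest(S\setminus(\nu+1)),\,f_n(x,y,\cdot)]_{\vec H},$$
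where $y$ is the variable at $\nu$. With $G=E^{X_\nu}$, Lemma~\ref{split} gives
$$[b,f_n]_{\vec X}=[b\rest\nu,\;x\mapsto j_G(g_n)(x,b_\nu)]_{\vec F}.$$
Let $w\in V_{\xi_\nu}$ code $\kappa$, $\vec F$, the seeds $b\rest\nu$ of $\vec F$, and the supports of the $f_n$. Note that $w$ and $\vec g=\la g_n:n<\omega\ra$ are the same for the two sides.

The model $M_G$ is closed under $\kappa$-sequences. So it computes the sequence $s=\la[b,f_n]_{\vec X}:n<\omega\ra$ from $j_G(\vec g)$, $b_\nu$ and $w$, and it evaluates correctly the sentence $\sigma$ with ordinals $s$ and any given pattern $r$. Thus there is a fixed first order formula $\Psi$ such that $\sigma$ is true if and only if $M_G\models\Psi(j_G(\vec g),b_\nu,w,r)$. Applying the factor embedding, which fixes $w$, we see that this holds if and only if
$$\{\la w',y\ra\in V_\kappa:\Psi(\vec g,y,w',r)\}\in E_{\la w,b_\nu\ra}.$$
The same computation applies to $(\vec X',b')$, and $E_{\la w,b_\nu\ra}=E_{\la w,b'_\nu\ra}$.
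\end{proof}

The next lemma changes all the coordinates at once.

\begin{lemma}\label{all}
Suppose $\vec X$ is rich, $S\subseteq I$ is countable, and $a\in\prod_{\nu\in S}X_\nu$. Then for any functions $f_n$, $n<\omega$, with supports in $S$, the map $[a,f_n]_I\mapsto[a,f_n]_{\vec X}$ is faithful.
\end{lemma}

\begin{proof}
Let $\F$ consist of all the maps
$$p:[a,f_n]_I\mapsto[b,f_n]_{\vec X}\qquad(n<\omega),$$
where $\vec X$ is any rich sequence on $I$, $S\subseteq I$ is countable, $a\in B^S$, $b\in\prod_{\nu\in S}X_\nu$, and for some \emph{finite-to-one} $k:S\to\omega$,
\begin{equation}\label{types}
\tp^\nu_{k(\nu)}(a_\nu)=\tp^\nu_{k(\nu)}(b_\nu)\quad\text{for all }\nu\in S.
\end{equation}
These maps are well defined and increasing, as $E_{a_\nu}=E_{b_\nu}$. The maps in the statement of the lemma are among them. We verify the conditions of Lemma~\ref{test}.

Let $p$ be as above. For each of the finitely many $\nu$ with $k(\nu)=0$, replace $b_\nu$ by $a_\nu$, replace $X_\nu$ by a $\nu$-rich set containing $a_\nu$, and reset $k(\nu)$ to $1$. This gives $p'\in\F$ with the same domain as $p$. By finitely many applications of Lemma~\ref{one}, $p'\circ p^{-1}$ is faithful. We keep the notation $\vec X,b,k$ for the data of $p'$. It suffices to show that $p'$ can be extended in $\F$ so as to put any countable set $Y$ into the domain, or into the range.

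Represent the ordinals in $Y$ by codes on the relevant side. Enlarge $S$ to contain their supports. At the new indices put $a_\nu=b_\nu=\emptyset$, and extend $k$ so that it stays positive and finite-to-one. For $\nu\in S$, collect the seeds which these codes use at $\nu$ into one seed. Call it $c_\nu\in B$ if we are extending the domain, and $d_\nu\in X_\nu$ if we are extending the range. By (\ref{types}) we can choose the other one of $c_\nu,d_\nu$ so that
$$\tp^\nu_{k(\nu)-1}(\la a_\nu,c_\nu\ra)=\tp^\nu_{k(\nu)-1}(\la b_\nu,d_\nu\ra).$$
In the first case richness lets us take $d_\nu\in X_\nu$. Now lift the old and the new codes to the seeds $\la a_\nu,c_\nu\ra$ and $\la b_\nu,d_\nu\ra$. The old codes keep their values on both sides, and $k-1$ is finite-to-one. This gives the required extension.
\end{proof}

\begin{theorem}\label{padded}
Suppose $I$ is a bounded subset of $\kappa$, $S\subseteq D\subseteq I$ is padded, and $c_n$, $n<\omega$, are codes with supports in $S$. Then the map $[c_n]_I\mapsto[c_n]_D$ is faithful.
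\end{theorem}

\begin{proof}
Lift the codes to the form $(a,f_n)$ with $a\in B^S$. Choose a rich $\vec X$ with $a_\nu\in X_\nu$ for $\nu\in S$. By Lemma~\ref{all} the maps $[c_n]_I\mapsto[a,f_n]_{\vec X}$ and $[c_n]_D\mapsto[a,f_n]_{\vec X\rest D}$ are faithful. By Corollary~\ref{same}, $[a,f_n]_{\vec X}=[a,f_n]_{\vec X\rest D}$.
\end{proof}

\section{The Chang model of an inner model.\label{innersec}}

We turn to Q1. Let $\mathrm{ZFC}^*$ be a finite fragment of ZFC large enough for the results above. For models with the same reals, $\equiv_\R$ denotes elementary equivalence with real parameters.

\begin{theorem}\label{closed}
Suppose $M$ is a transitive set which is closed under $\omega$-sequences and satisfies $\mathrm{ZFC}^*$ and ``$\kappa$ is a strong cardinal''. Choose $E$ in $M$ as in Section~\ref{products}, and let $\gamma$ be the value, in $M$, of the constant $\kappa$ in the product of $\omega_1$ copies of $E$. Then:
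\begin{enumerate}
\item[(1)] Every set of reals in $C$ is $|\tau|\cap\R$ for some term $\tau\in M$.
\item[(2)] $C\equiv_\R C_\gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
For an arbitrary set $I$ of ordinals of $V$, form the product of $I$ copies of $E$ using seeds and functions from $M$. The comparison of two codes is made in $M$, and it depends on their supports only through their relative position. So isomorphic index sets give isomorphic products. If $I$ has order type $<\kappa$, then the product is isomorphic to one formed in $M$, and its values $[c]_I$ are the ordinals of $M$. A descending sequence of codes would use only countably many indices. Hence the product is well-founded for every $I$, and $[c]_I$ is always defined.

Let $\theta>|M|$ be regular. A \emph{gap} of $S\subseteq\theta$ is a maximal non-empty interval of $\theta\setminus S$. Call $S$ \emph{tidy} if it is countable and all its gaps have uncountable cofinality. If $Z\prec H_{\theta^+}$ is countable, then $Z\cap\theta$ is tidy. Indeed, each gap ends at some $\beta\in Z$ in which $Z$ is not cofinal, and this implies $\mathrm{cf}(\beta)>\omega$. So every countable subset of $\theta$ is contained in a tidy set.

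For tidy $S$, let $\hat S$ consist of $S$ and the first $\omega_1$ elements of each gap. The order type of $\hat S$ is less than $\omega_1\cdot\omega_1$, hence less than $\kappa$.

\medskip
\noindent{\bf Claim 1:} If $S$ is tidy and the codes $c_n$, $n<\omega$, have supports in $S$, then the map $[c_n]_\theta\mapsto[c_n]_{\hat S}$ is faithful.
\medskip

Let $\F$ be the set of these maps. We apply Lemma~\ref{test}. Let $p\in\F$ be given by $S$ and the $c_n$.

For (b) we take $p'=p$. The ordinals in $Y$ are values of codes with supports in $\hat S$. Add to $S$ a countable initial segment of each gap, so that the resulting set $T$ contains these supports. Then $T$ is tidy and $\hat T=\hat S$. So the old and the new codes together give an extension of $p$ in $\F$.

For (a), choose codes whose values in $\theta$ are the ordinals in $Y$. Choose a tidy $T\supseteq S$ containing their supports. Let $q\in\F$ be given by $T$ and by the old and the new codes. Each gap of $S$ has uncountable cofinality, so it has a final segment which is a gap of $T$. Let $D\subseteq\hat T$ consist of $S$ and the first $\omega_1$ elements of each of these final segments. Then $(D,S)$ is order isomorphic to $(\hat S,S)$, and the triple $S\subseteq D\subseteq\hat T$ is padded.

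Collapse $\hat T$ to an ordinal below $\kappa$. The images of $S$ and $D$ are countable unions of intervals, so they belong to $M$. So does the image of the sequence $\la c_n:n<\omega\ra$. By Theorem~\ref{padded} in $M$, the map
$$q\circ p^{-1}:\;[c_n]_{\hat S}=[c_n]_D\;\longmapsto\;[c_n]_{\hat T}$$
is faithful in $M$, and hence in $V$. Claim 1 is proved.

\medskip
\noindent{\bf Claim 2:} The constant $\kappa$ has value $\theta$ in the product indexed by $\theta$. A code with support in $\theta$ and function into $\kappa$ has the same value for all regular $\theta'\ge\theta$.
\medskip

Suppose $c$ has support in $\nu<\theta$ and its function takes values below $\kappa$. By the $\kappa$-completeness of the ultrafilters in $M$, every code below $c$ is equivalent to one with support in $\nu$. So the value of $c$ does not depend on $\theta'$, and it is less than $\theta$. On the other hand, the codes with support $\{\nu\}$, seed $\kappa$ and the rank function $V_\kappa\to\kappa$ increase strictly with $\nu$. Claim 2 follows.

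\medskip
To prove (1), let $|\tau|$ be a set of reals, and take $\theta$ above the ordinals of $\tau$. By the two claims there is a faithful map $p$ from these ordinals into $M$. Then $p(\tau)\in M$, and $|p(\tau)|$ has the same reals as elements as $|\tau|$.

To prove (2), let $\theta<\theta'$ be regular and above $|M|$, and let $s\subseteq\theta$ be countable. Represent the elements of $s$ by codes with functions into $\kappa$, and let $S\subseteq\theta$ be a tidy set containing their supports. Then $S$ is tidy also in $\theta'$, with the same $\hat S$. Apply Claim 1, for both $\theta$ and $\theta'$, to these codes and the constant $\kappa$. By Claim 2, the map which fixes $s$ pointwise and sends $\theta$ to $\theta'$ is faithful. As $s$ was arbitrary, $C_\theta\prec C_{\theta'}$. Since $C$ is the union of this elementary chain, $C_\theta\prec C$.

Finally, Claim 1 for $S=\emptyset$ shows that the map $\theta\mapsto\gamma$ is faithful. Hence $C_\theta\equiv_\R C_\gamma$.
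\end{proof}

We obtain the following answer to Q1:

\begin{theorem}\label{inner}
Suppose $P$ is a transitive model of ZFC which contains all the reals and has a strong cardinal. Then $C\equiv_\R C^P$, and these two models have the same sets of reals. Each of these sets is $|\tau|\cap\R$ for a term $\tau\in P$.
\end{theorem}

\begin{proof}
Work in $P$. Choose $\eta$ of uncountable cofinality such that $V_\eta$ satisfies $\mathrm{ZFC}^*$ and has a strong cardinal. Let $M$ be the transitive collapse of an elementary submodel of $V_\eta$ which is closed under $\omega$-sequences and has size $2^{\aleph_0}$.

There is a map in $P$ from $\R$ onto $M$. So every $\omega$-sequence from $M$ in $V$ is coded by a real, whence it lies in $P$, and therefore in $M$. Thus Theorem~\ref{closed} applies to the same $M$ and $E$ both in $V$ and in $P$. The terms in $M$ have the same values in $M$, $P$ and $V$.
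\end{proof}

In particular, if there is a strong cardinal, then no forcing which adds no reals can change the theory of $C$.

\section{The Chang model of a forcing extension.\label{forcing}}

To compare two universes with the same reals, we need one model $P$ which lies in both. A small mouse provides it.

\begin{theorem}[\cite{ms}, \cite{zeman}]\label{mouse}
For an infinite set $A$ of ordinals, let $P(A)$ be an iterable premouse over $A$ which satisfies ZFC and ``there is a strong cardinal'', has no proper initial segment satisfying this theory, and is pointwise definable from $A$ and ordinals below $\sup A$.
\begin{enumerate}
\item[(1)] There is at most one such premouse.
\item[(2)] It exists if there is a Woodin cardinal above $\sup A$.
\item[(3)] If it exists in an inner model, then the same structure is $P(A)$ in $V$.
\end{enumerate}
\end{theorem}

Here (1) is by comparison, and (2) is by the background construction of \cite{ms}. Item (3) holds because such premice are below the sharp for a strong cardinal, so that their iterations are linear and their iterability is $\Pi^1_2$ in a code. Pointwise definability gives a canonical, and equally absolute, map $e_A$ from $\sup A$ onto $P(A)$.

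Suppose there is a Woodin cardinal. Let $Q=2^{<\omega_1}$, and identify a $Q$-generic filter with a set $A\subseteq\omega_1$. This forcing adds no countable sequences, so it does not change $C$. It preserves the Woodin cardinal, so $P(A)$ exists in $V[A]$. By genericity every real is coded by an interval of $A$, so $\R\subseteq P(A)$.

For $q\in Q$ and $\nu<\omega_1$, let $\rho(q,\nu)=\alpha$ if $q$ forces $e_{\dot A}(\nu)$ to be the ordinal $\alpha$. Let $\rho(q,\nu)=0$ if there is no such $\alpha$. Define $U$ to be the set of pairs of reals $(x,y)$ such that:
\begin{enumerate}
\item $x$ codes a pattern and a sequence $\la(q_n,\nu_n):n<\omega\ra$,
\item the pattern and the ordinals $\rho(q_n,\nu_n)$ form a term $\tau$, and
\item $y\in|\tau|$.
\end{enumerate}
By Theorem~\ref{inner}, applied to $P(A)$ in $V[A]$, \emph{every set of reals in $C$ is a section of $U$}.

\begin{lemma}\label{reals}
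Suppose $W_1$ and $W_2$ are inner models of ZFC with the same reals, and each has a Woodin cardinal. Then $C^{W_1}\equiv_\R C^{W_2}$ and $U^{W_1}=U^{W_2}$.
\end{lemma}

\begin{proof}
The two models have the same $\omega_1$ and the same $Q$. Let $A$ be generic over $V$ for this $Q$. Then $A$ is generic over both models. By Theorem~\ref{mouse}, $W_1[A]$ and $W_2[A]$ have the same $P(A)$ and $e_A$. Applying Theorem~\ref{inner} in each of them, we get
$$C^{W_1}=C^{W_1[A]}\equiv_\R C^{P(A)}\equiv_\R C^{W_2[A]}=C^{W_2}.$$

We can choose $A$ to extend any given condition. Hence $\rho^{W_1}=\rho^{W_2}$. Suppose $\alpha\in\ran(\rho)$, and choose $A$ so that $\alpha\in P(A)$. The $\omega$-sequences from $\alpha+1$ in $W_i$ are exactly those of the form $e_A\circ z$, where $z$ is an $\omega$-sequence from $\omega_1^{W_i}$ coded by one of the common reals. So $W_1$ and $W_2$ have the same terms of rank $\le\alpha$, and by induction these terms have the same values in both. It follows that $U^{W_1}=U^{W_2}$.
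\end{proof}

We need two results of Woodin on the countable stationary tower $\mathbb{Q}_{<\delta}$. If $K$ is $\Col(\omega,<\!\lambda)$-generic over $V$, let $\R_K=\bigcup_{\alpha<\lambda}\R^{V[K\rest\alpha]}$.

\begin{theorem}[Woodin, see {\cite[\S3.1]{larson}}]\label{tower}
Suppose $\lambda$ is the supremum of Woodin cardinals $\delta_0<\delta_1<\cdots$ and $\delta>\lambda$ is Woodin. Then in some forcing extension there are a $\Col(\omega,<\!\lambda)$-generic $K$ over $V$ and an elementary embedding $j:V\to N$, with $N$ transitive, such that $\R^N=\R_K$.
\end{theorem}

The model $N$ is obtained by forcing with $\mathbb{Q}_{<\delta}$ below a condition which makes the restriction of the generic to each $\mathbb{Q}_{<\delta_n}$ generic. It is the direct limit of the ultrapowers by these restrictions. It is well-founded because it embeds into the ultrapower by the whole generic.

The filter $K$ can be prescribed in advance. For some condition $q$, every generic containing $q$ is the value of the name for $K$ in a further extension, obtained by forcing with the quotient. Any generic has a finite modification which contains $q$, and this does not change $\R_K$.

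\begin{theorem}[Woodin's Tree Production Lemma, see \cite{steel}]\label{tpl}
Suppose $\delta$ is Woodin and $\varphi(x)$ is a formula such that:
\begin{enumerate}
\item[(1)] If $G$ is generic over $V$ for a forcing of size $<\delta$, and $H$ is generic over $V[G]$ for a forcing of size $\le\delta$, then $V[G]$ and $V[G][H]$ agree about $\varphi(x)$ for all reals $x\in V[G]$.
\item[(2)] If $G$ is $\mathbb{Q}_{<\delta}$-generic, then $V[G]$ and the generic ultrapower agree about $\varphi(x)$ for all reals $x\in V[G]$.
\end{enumerate}
Then $\{x\in\R:\varphi(x)\}$ is $<\!\delta$-universally Baire.
\end{theorem}

We can now answer Q2 and Q3.

\begin{theorem}\label{main}
Suppose $\lambda$ is the supremum of Woodin cardinals $\delta_0<\delta_1<\cdots$ and there is a Woodin cardinal above $\lambda$. Then:
\begin{enumerate}
\item[(1)] If $H$ is generic for a forcing in $V_\lambda$, then $C^V$ and $C^{V[H]}$ satisfy the same sentences with parameters from $\R^V$.
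\item[(2)] Every set of reals in $C$ is $<\!\lambda$-universally Baire.
\item[(3)] $C\models\mathrm{AD}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $H$ be as in (1). The hypothesis of the theorem still holds in $V[H]$, for a tail of the $\delta_n$. Let $K$ be $\Col(\omega,<\!\lambda)$-generic over $V[H]$. The collapse absorbs the small forcing, so there is a generic $K_0$ over $V$ with $V[K_0]=V[H][K]$ and $\R_{K_0}=\R_K$. Apply Theorem~\ref{tower} to $V$ and $K_0$, and to $V[H]$ and $K$. In a further forcing extension we get elementary embeddings
$$j_1:V\to N_1,\qquad j_2:V[H]\to N_2$$
into transitive models with the same reals. Both models have Woodin cardinals, so Lemma~\ref{reals} applies to them. The embeddings fix reals. Hence (1) holds, and also
\begin{equation}\label{abs}
U^V=U^{V[H]}\cap V.
\end{equation}

For (2), we apply Theorem~\ref{tpl} at each $\delta_n$ to the formula which defines $U$. Its first hypothesis is (\ref{abs}) with $V[G]$ as the ground model. For the second, the generic ultrapower has the same reals as $V[G]$, and both models have Woodin cardinals, so we can use Lemma~\ref{reals}. Thus $U$ is $<\!\lambda$-universally Baire. So are its sections, and these include all the sets of reals in $C$.

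Since $\lambda$ is a limit of Woodin cardinals, the $<\!\lambda$-universally Baire sets are homogeneously Suslin, and hence determined (\cite{martinsteel}, \cite{steel}). Winning strategies are reals, so they belong to $C$. This proves (3).
\end{proof}

\begin{corollary}\label{class}
Suppose there is a proper class of Woodin cardinals. Then the theory of $C$ with real parameters is invariant under set forcing, every set of reals in $C$ is universally Baire, and $C\models\mathrm{AD}$.
\end{corollary}

\begin{proof}
The hypothesis of Theorem~\ref{main} holds for arbitrarily large $\lambda$.
\end{proof}

The same hypothesis therefore gives forcing absoluteness for every inner model with a fixed definition in $C$. For $C^2(\omega)$ this weakens the assumption used in \cite{mv}.

If $C\models\mathrm{AD}$, then $L(\R)\models\mathrm{AD}$. By a theorem of Woodin the latter has the consistency strength of $\omega$ Woodin cardinals. So the strength of determinacy in the Chang model lies between $\omega$ and $\omega+1$ Woodin cardinals.

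\section{Open questions}

\begin{enumerate}
\item What is the exact consistency strength of $C\models\mathrm{AD}$? We used the last Woodin cardinal only to make the model $N$ of Theorem~\ref{tower} well-founded.
\item Can the strong cardinal in Theorem~\ref{inner} be weakened to an extender of the length used in \cite{mitchell}? The proof needs only the one extender $E$, and we made no effort to keep it short.
\item Suppose there is a proper class of Woodin cardinals and $H$ is set generic. Is there an elementary embedding of $C^V$ into $C^{V[H]}$? By Corollary~\ref{class} the two models are elementarily equivalent.
\item Is a Woodin limit of Woodin cardinals needed for the forcing absoluteness of the model $C_{\omega_1\omega}(\mathtt{aa})$ considered in \cite{mv}? Lemma~\ref{one} does not extend to it directly, because a countably closed ultrapower need not be correct about stationarity.
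\end{enumerate}

\begin{thebibliography}{99}

\bibitem{chang}
C.~C. Chang.
Sets constructible using $L_{\kappa\kappa}$.
In {\em Axiomatic Set Theory}, Proc. Sympos. Pure Math. XIII, Part I, pages 1--8. Amer. Math. Soc., 1971.

\bibitem{dehornoy}
Patrick Dehornoy.
Solution d'une conjecture de Bukovsky.
{\em C. R. Acad. Sci. Paris S\'er. A-B}, 281:A821--A824, 1975.

\bibitem{gs}
Takehiko Gappo and Grigor Sargsyan.
Determinacy in the Chang model.
Preprint, 2023.

\bibitem{gitik}
Moti Gitik.
Blowing up power of a singular cardinal---wider gaps.
{\em Ann. Pure Appl. Logic}, 116:1--38, 2002.

\bibitem{kmv}
Juliette Kennedy, Menachem Magidor, and Jouko V\"a\"an\"anen.
Inner models from extended logics: Part 1.
{\em J. Math. Log.}, 21(2):2150012, 2021.

\bibitem{kunen}
Kenneth Kunen.
A model for the negation of the axiom of choice.
In {\em Cambridge Summer School in Mathematical Logic}, Lecture Notes in Math. 337, pages 489--494. Springer, 1973.

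\bibitem{larson}
Paul~B. Larson.
{\em The stationary tower}.
University Lecture Series 32. Amer. Math. Soc., 2004.

\bibitem{mv}
Menachem Magidor and Jouko V\"a\"an\"anen.
New inner models from second order logics.
arXiv:2508.17672, 2025.

\bibitem{martinsteel}
Donald~A. Martin and John~R. Steel.
A proof of projective determinacy.
{\em J. Amer. Math. Soc.}, 2:71--125, 1989.

\bibitem{mitchell}
William~J. Mitchell.
The sharp for the Chang model is small.
{\em Arch. Math. Logic}, 56:935--982, 2017.

\bibitem{ms}
William~J. Mitchell and John~R. Steel.
{\em Fine structure and iteration trees}.
Lecture Notes in Logic 3. Springer, 1994.

\bibitem{steel}
John~R. Steel.
The derived model theorem.
In {\em Logic Colloquium 2006}, pages 280--327. Cambridge University Press, 2009.

\bibitem{woodin}
W.~Hugh Woodin.
Determinacy and generic absoluteness.
To appear.

\bibitem{zeman}
Martin Zeman.
{\em Inner models and large cardinals}.
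De Gruyter, 2002.

\end{thebibliography}

\end{document}
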